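\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\bD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{MainMain}{Main Theorem}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem*{TheoOthers}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\begin{document}

\title{On the rigidity of convergent Birkhoff Normal Forms}
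\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Krikorian proved that the Birkhoff Normal Form of a real analytic symplectic diffeomorphism diverges in general, by showing that in dimension two its convergence makes the gaps between invariant circles abnormally small. We prove that there are no gaps at all. If the normal form of a real analytic area preserving map, at an irrational elliptic fixed point or at a Brjuno invariant circle, converges and is not linear, then the map is conjugate to it by a $C^1$ symplectic diffeomorphism which is real analytic off the equilibrium. For an invariant circle with nonzero twist the conjugacy is real analytic on a full neighborhood, which answers a question of Krikorian in this case. As applications, the normal form of the conservative H\'enon map diverges for every irrational rotation number, and in every dimension there are polynomial symplectic maps with any prescribed nonresonant frequency vector and a divergent normal form.
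\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\T=\R/2\pi\Z$. We study a real analytic area preserving diffeomorphism $f$ near an \emph{elliptic equilibrium} $O$, which is either a point or a circle. In the terminology of Krikorian \cite{K}, there are two cases.
\begin{itemize}
\item \emph{Cartesian Coordinates} (CC). Here $O=\{0\}\subset\R^2$. We write $x+iy=\sqrt{2r}\,e^{-i\theta}$ and assume that $Df(0)$ is the rotation $\theta\mapsto\theta+2\pi\omega$, where $\omega$ is \emph{any irrational number}.
\item \emph{Action-Angle} (AA). Here $O=\T\times\{0\}\subset\T\times\R$ and
\[
f(\theta,r)=(\theta+2\pi\omega+O(r),\ r+O(r^2)).
\]
We assume that $\omega$ is a \emph{Brjuno number}: it is irrational and its convergents $p_n/q_n$ satisfy $\sum_n q_n^{-1}\ln q_{n+1}<\infty$. Diophantine numbers have this property.
\end{itemize}
These assumptions on $\omega$ are part of the meaning of (CC) and (AA) throughout the paper. For a function $B$ of the action we set $\Phi_B(\theta,r)=(\theta+B'(r),r)$.

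\subsection{Birkhoff Normal Forms}
The following result is classical \cite{Bi,SM}; see also \cite{K}.

\begin{TheoOthers}[Birkhoff]
There is a unique formal series $BNF(f)=2\pi\omega r+O(r^2)$ with the following property. For every $n$, some real analytic symplectic map of the form $id+O^2(x,y)$, resp.\ $id+(O(r),O(r^2))$, conjugates $f$ to a map having the same $n$-jet along $O$ as $\Phi_{BNF(f)}$.
\end{TheoOthers}

In the (AA) case the proof only uses the bound $\operatorname{dist}(k\omega,\Z)^{-1}\le e^{o(|k|)}$, which holds for Brjuno numbers. The theorem also holds at nonresonant elliptic fixed points in $\R^{2d}$. We call the Birkhoff Normal Form (BNF) \emph{trivial} if it equals $2\pi\omega r$, and we say that $f$ is \emph{twist} if the coefficient of $r^2$ in $BNF(f)$ is not zero.

The normalizing transformations diverge generically (Siegel \cite{Si}), and also for certain polynomial maps (Moser \cite{Mo}). They converge at a nonresonant equilibrium of an analytically integrable system (Ito \cite{It}). Eliasson asked whether the BNF itself can diverge. P\'erez-Marco \cite{PM} showed that, for a given frequency, one divergent example makes divergence typical. Gong \cite{G} and Yin \cite{Y} gave examples with Liouville frequencies. The question was settled for all nonresonant frequencies by Krikorian \cite{K}, who proved that divergence is prevalent among symplectic maps, and by Fayad \cite{F}, who constructed entire Hamiltonians with a divergent BNF.

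These results leave open \emph{which} maps have a convergent BNF. The following question is raised in \cite[\S1.1]{K}. A positive answer for invariant tori of Hamiltonian flows is conjectured by de la Llave and Saprykina \cite{LS}.

\begin{question}
At a Diophantine elliptic equilibrium of a real analytic system, does a convergent and nondegenerate BNF force integrability?
\end{question}

Rigidity of this kind is known for normal forms of special shape. Examples are the trivial BNF with a Diophantine frequency (Bruno \cite{Br}, R\"ussmann \cite{Ru}) and a class of normal forms at a torus of frequency zero \cite{LS}. It fails for some degenerate normal forms in higher dimension (Farr\'e and Fayad \cite{FF}). For area preserving maps we prove the following.

\begin{MainMain}\label{M1}
In the (CC) or the (AA) case, assume that $BNF(f)$ converges and is not trivial. Then there is a $C^1$ symplectic diffeomorphism $Z$ between two neighborhoods of $O$, equal to the identity on $O$ and real analytic outside $O$, such that near $O$
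\[
Z^{-1}\circ f\circ Z=\Phi_{BNF(f)} .
\]
\end{MainMain}

No twist condition is required, and at a fixed point there is no arithmetic condition.

\begin{MainMain}\label{M2}
In the (AA) case, assume that $f$ is twist. Then $BNF(f)$ converges if and only if $f$ is conjugate near $O$, by a real analytic symplectic diffeomorphism equal to the identity on $O$, to a map of the form $\Phi_B$.
\end{MainMain}

This answers the Question for maps of the annulus. At a fixed point, Main Theorem \ref{M1} gives integrability, but we do not prove that $Z$ is analytic at the point $O$ itself. We do not address the Question in higher dimension.

\subsection{Invariant circles}
Let $m_f(\rho)$ be the area of the set of points of $\{|r|<\rho\}$ that lie on no invariant $C^1$ circle going around $O$ and contained in $\{|r|<2\rho\}$. The main result of \cite{K} is an estimate of this quantity.

\begin{TheoOthers}[Krikorian {\cite[\S1.2]{K}}]
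Let $f$ be twist, let $\omega$ be Diophantine, and put $\tau=\limsup \ln q_{n+1}/\ln q_n$. If $BNF(f)$ converges, then for every $\beta>0$ and small $\rho$
\[
m_f(\rho)\lesssim\exp\bigl(-\rho^{-\frac2{1+\tau}+\beta}\bigr).
\]
\end{TheoOthers}

For Liouville fixed points, \cite{K} gives a related bound along a sequence of scales. Main Theorem \ref{M1} replaces both bounds by zero.

\begin{Main}\label{A}
In the (CC) or the (AA) case, if $BNF(f)$ converges and is not trivial, then $m_f(\rho)=0$ for all small $\rho$, and circles of periodic points accumulate on $O$. In particular, if $f$ has only countably many periodic orbits in some neighborhood of $O$, then $BNF(f)$ is trivial or divergent.
\end{Main}

\subsection{Explicit maps with a divergent BNF}
Unlike a prevalence statement, the criterion of Theorem \ref{A} can be checked on a given map.

\begin{Main}\label{B}
The Birkhoff Normal Form diverges in each of the following situations.
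\begin{enumerate}
\item The H\'enon map $(x,y)\mapsto(y,-x+2\cos(2\pi\omega)y+y^2)$ at the origin, for every irrational $\omega$.
\item The standard map $(x,y)\mapsto(x+y+\lambda\sin x,\,y+\lambda\sin x)$ at $(\pi,0)$, when $\lambda=2-2\cos2\pi\omega$ with $\omega$ irrational.
\item The standard map with $\lambda\neq0$, at every real analytic invariant graph on which it is analytically conjugate to a Brjuno rotation.
\end{enumerate}
\end{Main}

In any dimension, one fixed cubic shear is enough to make the BNF diverge. For $\zeta\in\R$ and $(x,y)\in\R^d\times\R^d$ let $S_\zeta(x,y)=(x,\,y_1+\zeta x_1^3,y_2,\dots,y_d)$. For $\omega\in\R^d$ let $R_\omega$ be the product of the planar rotations $\theta_i\mapsto\theta_i+2\pi\omega_i$.

\begin{Main}\label{C}
Let $d\ge1$ and let $1,\omega_1,\dots,\omega_d$ be rationally independent. The cubic polynomial map $R_\omega\circ S_1$ has a divergent BNF. Moreover, for every real analytic symplectic germ $f=R_\omega+O^2(x,y)$, the set of $\zeta\in\R$ for which $BNF(f\circ S_\zeta)$ converges has zero logarithmic capacity.
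\end{Main}

To our knowledge, no polynomial map with a divergent BNF at a nonresonant elliptic point was known before.

\subsection{About the proofs}
Write $f$ as the time-$2\pi$ map of a periodic Hamiltonian $H$, and let $\Xi=BNF(f)/2\pi$. For complex actions $r$ whose frequency $\Xi'(r)$ is not too close to the real axis, the Hamilton--Jacobi equation
\[
\pa_tS+H(\theta,r+\pa_\theta S,t)=\alpha_H(r)
\]
has no small divisors. It defines a holomorphic function $\alpha_H$, a complex version of Mather's $\alpha$-function, on some petals with vertex $0$. The difference $\alpha_H-\Xi$ is flat at $0$. The proof then has two parts.

\smallskip\noindent\emph{Quasi-analyticity: $\alpha_H=\Xi$.}
Suppose that $\alpha_H-\Xi$ has size $e^{-U_j}$ where the frequency is at distance about $e^{-j}$ from $\omega$. A KAM scheme approximates this function, with a precision chosen in terms of $U_j$, by a holomorphic function on an annulus with small holes. This gives an inequality of the type $U''\le C(e^{-j}U+\beta_j)U$, where $\sum j\beta_j<\infty$. If $\alpha_H\ne\Xi$, the Phragm\'en--Lindel\"of principle in a petal gives $U_j=o(e^j)$. This is just what is needed for the inequality to force $U_j=O(j)$, which contradicts flatness.

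\smallskip\noindent\emph{Rigidity: $\alpha_H=\Xi$ implies integrability.}
At second order in the perturbation, a resonance contributes to $\alpha_H$ a double pole whose coefficient is a sum of squares. The identity $\alpha_H=\Xi$ therefore makes the resonant terms negligible, and a Newton scheme runs without removing any resonance. This scheme loses analyticity in the angle, which we recover by using complex actions again.

\smallskip
Three ideas come from \cite{K}: KAM normal forms on complex domains with holes, the estimate of the harmonic measure of the holes (the ``No-Screening Principle''), and the positivity of the second order resonant term (the ``Extension Principle''). Complex frequencies go back to Kolmogorov, Arnold and Herman. They are used for invariant curves and Mather's functions in \cite{CMS,CMSS}, and recently in \cite{FKT,He}. The uniqueness property of \cite{CMS} starts from a set of frequencies of positive linear measure, and it is pointed out in \cite[\S1.1]{K} that such properties do not seem to suffice here. It is also suggested there that analyticity of Mather's function should imply integrability. The main new ingredient of this paper is uniqueness from the Taylor series at a \emph{single} frequency (Proposition \ref{QA} and Theorem \ref{alpha}).

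\subsection{Plan of the paper}
Section \ref{s2} fixes the setting. Section \ref{s3} proves the quasi-analyticity criterion. The function $\alpha_H$ is constructed in Section \ref{s4}, and Section \ref{s5} shows that it equals $\Xi$. Section \ref{s6} contains the Newton scheme. The Main Theorems and Theorem \ref{A} are proved in Section \ref{s7}, and Theorems \ref{B} and \ref{C} in Section \ref{s8}. Four elementary lemmas are proved in the Appendix.

\section{Notation and preliminaries}\label{s2}

We write $\bD(a,d)$ for the open disk of center $a$ and radius $d$. For an open set $V\subset\C$ we put $V-d=\{a:\overline\bD(a,d)\subset V\}$. The letter $C$ denotes positive constants that may change from line to line.

\subsection{Norms}
For $F(\theta,r,t)=\sum_{k,l\in\Z}F_{k,l}(r)e^{i(k\theta+lt)}$, with $F_{k,l}$ holomorphic on $V$, and for $h\ge0$, set
\[
\|F\|_{h,V}=\sum_{k,l}e^{h|k|}\sup_V|F_{k,l}|,\qquad \av F=F_{0,0}.
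\]
This is a Banach algebra norm. No analyticity in $t$ is required. The algebra of those $F$ that do not depend on $r$ is denoted by $(\cA_h,\|\cdot\|_h)$. We have
\begin{equation}\label{cauchy}
\|\pa_\theta F\|_{h-\delta,V}\le\delta^{-1}\|F\|_{h,V},\qquad
\|\pa_rF\|_{h,V-d}\le d^{-1}\|F\|_{h,V}.
\end{equation}
We call $F$ \emph{real} if $F_{-k,-l}(\bar r)=\overline{F_{k,l}(r)}$.

\subsection{Lie transforms}
The vector field of $H$ is $X_H=(\pa_rH,-\pa_\theta H)$, and $\{F,G\}=\pa_\theta F\pa_rG-\pa_rF\pa_\theta G$. Given $\chi(\theta,r,t)$, let $L=\{\cdot,\chi\}$ and let $\Psi^s$ be the flow of $X_\chi$ with $t$ frozen, so that $P\circ\Psi^s=e^{sL}P$. The change of variables $\Psi^s$ transforms $H$ into the Hamiltonian $H^s$ given by
\begin{equation}\label{lie}
\pa_sH^s=\{H^s,\chi\}-\pa_t\chi,\qquad H^0=H.
\end{equation}
If $H=\Omega(r)+F$ and $G=(\pa_t+\Omega'\pa_\theta)\chi$, then
\begin{equation}\label{lie2}
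H^s=\Omega+e^{sL}F-\int_0^se^{s'L}G\,ds'.
\end{equation}

\begin{lemma}\label{Lie}
Let $0<2\delta<h$ and $\|\chi\|_{h,V}\le\vartheta\,\delta d$, with $\vartheta$ smaller than a suitable constant. For $0\le s\le1$ and every $P$, the series $e^{sL}P$ converges and
\[
\|e^{sL}P-P\|_{h-2\delta,V-2d}\le C\vartheta\|P\|_{h,V}.
\]
Hence $\|H^s-\Omega-F+sG\|_{h-2\delta,V-2d}\le C\vartheta(\|F\|_{h,V}+\|G\|_{h,V})$.
\end{lemma}

\begin{proof} See Appendix \ref{aLie}. \end{proof}

\subsection{Suspension}
Until the end of Section \ref{s7} we assume that $BNF(f)$ converges and is not trivial. We put $\Xi=BNF(f)/2\pi$, and we denote by $m\ge1$ the order of vanishing of $\Xi'-\omega$ at $0$.

We say that a function has \emph{order $n$} if it is smooth and $2\pi$-periodic in $t$, holomorphic in a complex neighborhood of $O$ independent of $t$, and is $O(r^n)$ in the (AA) case, resp.\ $O(|(x,y)|^{2n})$ in the (CC) case. In the latter case $n$ may be a half-integer.

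\begin{lemma}\label{susp}
After a change of coordinates as in Birkhoff's theorem, $f$ is the time-$2\pi$ map of $H=\Xi(r)+F$, where $F$ is real and has order $N=1000(m+1)$.
\end{lemma}

\begin{proof}
By Birkhoff's theorem we may assume $f=\Phi_{2\pi\Xi}\circ g$, where $g-id$ vanishes on $O$ to as high an order as we wish. Since $g$ fixes $O$ pointwise, it is exact. So it has a real analytic generating function $W$ of order $N$. In the (CC) case this means that $g(x,y)=(\tilde x,\tilde y)$ with $\tilde x=x+\pa_{\tilde y}W(x,\tilde y)$ and $y=\tilde y+\pa_xW(x,\tilde y)$. The formulas in $(\theta,r)$ are the same.

The maps $g_s$ generated by $sW$, $0\le s\le1$, form an isotopy with Hamiltonian $W_s(\tilde x,\tilde y)=W(x,\tilde y)$, again of order $N$. Let $s(t)$ be smooth, with values in $[0,1]$, equal to $0$ near $t=0$ and to $1$ near $t=2\pi$. The isotopy $\Phi_{t\Xi}\circ g_{s(t)}$ has Hamiltonian $\Xi+s'(t)W_{s(t)}\circ\Phi_{-t\Xi}$, which extends periodically in $t$.
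\end{proof}

\subsection{The frequency as a coordinate}\label{cover}
Put $r=\xi^2$ and
\[
z=\Xi'(r)-\omega .
\]
The map $\xi\mapsto z$ is a covering of degree $2m$ from a punctured neighborhood $\Sigma$ of $0$ onto a punctured disk. Both $r$ and $z$ are local coordinates on $\Sigma$, and $|r|\asymp|z|^{1/m}$. Since $\sqrt r=\xi$ is single valued on $\Sigma$, the coefficients $F_{k,l}$ are holomorphic on $\Sigma$ in both cases.

Fix $M\ge1+\sup_\Sigma|\Xi''|$. If $V$ is an open subset of the punctured $z$-disk, the suprema in $\|\cdot\|_{h,V}$ are taken over the preimage of $V$ in $\Sigma$. As $\pa_r=\Xi''\pa_z$, the estimates \eqref{cauchy} and Lemma \ref{Lie} remain true for such $V$, with constants depending on $M$.

\section{A quasi-analyticity criterion on annuli with holes}\label{s3}

Fix $Y\ge1$ and let
\[
\Pi=\{z\in\C:\ |\Im z|>Y|z|^2\}.
\]
This is the union of two disks tangent to the real axis at $0$. Fix radii $R_j\in[e^{-j},e^{1/2-j}]$ and numbers $\beta_j\ge0$ with $\sum j\beta_j<\infty$. Put $A_j=\{R_{j+1}\le|z|\le R_{j-1}\}$.

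\begin{prop}\label{QA}
Let $\ph$ be holomorphic on $\Pi$, with $|\ph|\le1$ and $\ph(z)=O(|z|^n)$ for every $n$. Assume that there is $C$ such that the following holds for all large $j$ and all $E\in[j,e^j]$, with $\rho=e^{-j}$. There are finitely many closed disks $D_i=\overline\bD(a_i,d_i)$, disjoint from $\Pi$, with $|a_i|\le e^5\rho$ and $0<d_i<\rho$, and a function $\psi$ holomorphic on an open set containing $A_j\smallsetminus\bigcup D_i$, such that
\begin{gather}
|\psi|\le1,\qquad |\ph-\psi|\le e^{-2E}\ \text{ on }A_j\cap\Pi,\label{QA1}\\
P(z):=\sum_i\frac{\ln(e^6\rho/|z-a_i|)}{\ln(e^6\rho/d_i)}\le C(\rho E+\beta_j)\quad\text{for }|z|=R_j.\label{QA2}
\end{gather}
Then $\ph\equiv0$.
\end{prop}

We need a form of the Phragm\'en--Lindel\"of principle (compare \cite{AH}). Put
\[
U_j=-\ln\sup\{|\ph(z)|:\ z\in\Pi,\ |z|=R_j\}.
\]

\begin{lemma}\label{PL}
If $\ph$ is holomorphic on $\Pi$, $|\ph|\le1$ and $\ph\not\equiv0$, then $U_j=o(e^j)$.
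\end{lemma}

\begin{proof} See Appendix \ref{aPL}. \end{proof}

\begin{proof}[Proof of Proposition \ref{QA}]
Assume $\ph\not\equiv0$. Then $U_j=o(e^j)$ by Lemma \ref{PL}, and $U_j/j\to\infty$ because $\ph$ is flat. For large $j$ we can therefore use the hypothesis with $E=10U_j$.

\smallskip\noindent\emph{1) A three circles inequality.}
Let $\ell$ be the affine function of $\ln|z|$ equal to $\min(U_{j\pm1},E)$ on $|z|=R_{j\pm1}$, and let $\ell_j$ be its value on $|z|=R_j$. Let $\mathfrak h(z)$ be the harmonic measure of $\pa A_j\smallsetminus\Pi$ in $A_j$. This set consists of four arcs of angle $O(\rho)$, and the ratios $R_j/R_{j+1}$ lie in $[e^{1/2},e^{3/2}]$. Hence $\mathfrak h\le C\rho$ on $|z|=R_j$. We claim that on $A_j\smallsetminus\bigcup D_i$
\begin{equation}\label{barrier}
\ln|\psi|\le-\ell+e^{-E}+E(P+\mathfrak h).
\end{equation}
Note that $0\le\ell\le E$ and that each term of $P$ is nonnegative on $A_j$. On $\pa D_i$ we have $P\ge1$, and inside the four arcs $\mathfrak h=1$. At these points \eqref{barrier} follows from $|\psi|\le1$. On $\pa A_j\cap\Pi$ it follows from
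\[
|\psi|\le e^{-U_{j\pm1}}+e^{-2E}\le e^{-\ell}(1+e^{-E}).
\]
The difference of the two sides of \eqref{barrier} is subharmonic and bounded above, and only the endpoints of the arcs have been left out. The maximum principle proves the claim.

We have $e^{-2E}\le e^{-E}e^{-\ell}$. So \eqref{QA1}, \eqref{QA2} and \eqref{barrier} give
\begin{equation}\label{three}
\ell_j\le U_j+2e^{-E}+CE(\rho E+\beta_j)\le U_j+C(e^{-j}U_j+\beta_j)U_j .
\end{equation}
The right-hand side is $(1+o(1))U_j$. The number $\ell_j$ is an average of the two numbers $\min(U_{j\pm1},E)$ with weights at least $1/4$. Hence both are at most $5U_j<E$, and they are equal to $U_{j\pm1}$. In terms of the slopes $s_j=(U_{j+1}-U_j)/\ln(R_j/R_{j+1})$, inequality \eqref{three} now reads
\begin{equation}\label{slopes}
s_j\le s_{j-1}+W_jU_j,\qquad W_j=C(e^{-j}U_j+\beta_j)\longrightarrow0 .
\end{equation}

\smallskip\noindent\emph{2) Growth of $U_j$.}
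Let $X_j=U_j/10+s_{j-1}^+$, where $s^+=\max(s,0)$. When $W_j\le1/100$ we have $s_j^+\le s_{j-1}^++X_j/10\le\frac{11}{10}X_j$. Since $U_{j+1}\le U_j+2s_j^+$, we get $X_{j+1}\le\frac32X_j$. Thus $U_j=O((3/2)^j)$, and since $3/2<e$ it follows that $\sum jW_j<\infty$.

Now fix a large $j_0$ and let $\bar s_j=\max(1,s_{j_0},\dots,s_j)$. Then $U_j\le Cj\bar s_{j-1}$, so \eqref{slopes} gives $\bar s_j\le(1+CjW_j)\bar s_{j-1}$. The sequence $\bar s_j$ is therefore bounded, and $U_j=O(j)$. This contradicts $U_j/j\to\infty$.
\end{proof}

\section{The complex $\alpha$-function}\label{s4}

\subsection{The Hamilton--Jacobi equation}
We call a Hamiltonian $H$ \emph{admissible} at $r\in\C$ if, for some $M\ge1$, $0<\kappa\le1$ and $h>0$, it can be written on $\Delta=\bD(r,\kappa)$ as $H=\Omega+F$, with $\Omega$ a function of the action and
\begin{equation}\label{adm}
|\Im\Omega'(r)|\ge\kappa,\qquad\sup_\Delta|\Omega''|\le M,\qquad\|F\|_{h,\Delta}\le\e\le\frac{\kappa^2}{16M^3}.
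\end{equation}
Put $\varpi=\Omega'(r)$. Let $\cK$ be the operator that multiplies the Fourier coefficient of index $(k,l)$ by $(\varpi+l/k)^{-1}$ if $k\ne0$, and by $0$ if $k=0$. Its norm on $\cA_0$ and on $\cA_h$ is at most $1/\kappa$.

\begin{lemma}\label{HJ}
Under \eqref{adm} there is a unique $v\in\cA_0$ with $\|v\|_0\le\kappa/(8M^2)$ such that, for some $S\in\cA_0$ and $\alpha\in\C$,
\begin{equation}\label{hj}
v=\pa_\theta S,\qquad\pa_tS+H(\theta,r+v,t)=\alpha .
\end{equation}
It belongs to $\cA_h$. With $v_1=-\cK F(\cdot,r,\cdot)$, and all functions evaluated at $r$, one has
\begin{align}
\alpha&=\Omega+\av F+O(\e^2\kappa^{-2})=\Omega+O(\e),\label{ex1}\\
\alpha&=\Omega+\av F+\frac{\Omega''}2\sum_{k\ne0,\ l}\frac{F_{k,l}F_{-k,-l}}{(\Omega'+l/k)^2}+\av{v_1\pa_rF}+O(\e^3\kappa^{-4}).\label{ex2}
\end{align}
The implied constants depend only on $M$.
\end{lemma}

\begin{proof}
Let $\cN(v)=H(\theta,r+v,t)-\Omega(r)-\varpi v$. Equation \eqref{hj} reads $(\pa_t+\varpi\pa_\theta)S=\alpha-\Omega(r)-\cN(v)$. The modes $(0,l)$ with $l\ne0$ only determine $S_{0,l}$. The other modes say that
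\[
v=-\cK\cN(v),\qquad\alpha=\Omega(r)+\av{\cN(v)}.
\]
On the ball of radius $\kappa/(8M^2)$ of $\cA_0$ or of $\cA_h$, Taylor expansion in $v$ and Cauchy's estimates give
\begin{equation}\label{aclose}
\|\pa_rH(\theta,r+v,t)-\varpi\|\le2M\|v\|+4\e/\kappa\le\kappa/2 .
\end{equation}
So $-\cK\cN$ is $\frac12$-Lipschitz on this ball. It maps the ball into itself, since $\|\cK\cN(0)\|\le\e/\kappa\le\kappa/(16M^2)$. This gives existence, uniqueness and $\|v\|_h\le2\e/\kappa$.

It follows that $\cN(v)=F+O(\e^2\kappa^{-2})$. This proves \eqref{ex1} and shows that $v-v_1=O(\e^2\kappa^{-3})$. Finally, $\cN(v)=F+\frac12\Omega''v^2+v\pa_rF+O(\e^3\kappa^{-4})$, and replacing $v$ by $v_1$ costs $O(\e^3\kappa^{-4})$. Taking the mean gives \eqref{ex2}.
\end{proof}

We write $\alpha=\alpha_H(r)$. Equation \eqref{hj} involves only $H$, and the balls in which uniqueness holds are nested. Hence $\alpha_H(r)$ depends neither on the decomposition $H=\Omega+F$ nor on $M,\kappa,h$. If \eqref{adm} holds with the same data at all points near $r$, as it will in our applications, then $\alpha_H$ is holomorphic near $r$. Indeed, the iterates of the contraction are holomorphic in $r$ and converge uniformly.

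\subsection{Invariance}

\begin{lemma}\label{inv}
Let $H^s=\Omega+F^s$, $0\le s\le1$, solve \eqref{lie} and satisfy \eqref{adm} with the same $\Omega,M,\kappa,h$. Assume that $s\mapsto F^s$ is $C^1$ for the norm $\|\cdot\|_{h,\Delta}$, and that $\chi$ and $\pa_t\chi$ have finite norm. Then $\alpha_{H^s}(r)$ does not depend on $s$.
\end{lemma}

\begin{proof}
The fixed point $v$ depends in a $C^1$ way on $s$, and so do $\alpha$ and $S$ (normalized by $\av S=0$). Put
\[
a=\pa_rH^s(\theta,r+v,t),\qquad \mathcal D=\pa_t+a\pa_\theta,\qquad\tilde\chi=\chi(\theta,r+v,t).
\]
Since $v\in\cA_h$, we may differentiate \eqref{hj} in $\theta$, which gives $\mathcal Dv=-\pa_\theta H^s$. Hence $\mathcal D\tilde\chi=\pa_t\chi-\{H^s,\chi\}=-\pa_sH^s$, the right-hand sides being evaluated at $(\theta,r+v,t)$. Differentiating \eqref{hj} in $s$ gives $\mathcal D\pa_sS+\pa_sH^s=\pa_s\alpha$.

So $w=\pa_sS-\tilde\chi$ satisfies $\mathcal Dw=\pa_s\alpha$, a constant. It follows that $\pa_\theta w=-\cK((a-\varpi)\pa_\theta w)$, and \eqref{aclose} forces $\pa_\theta w=0$. Then $\pa_s\alpha=\av{\pa_tw}=0$.
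\end{proof}

\subsection{Flatness}
We return to the Hamiltonian $H=\Xi+F$ of Lemma \ref{susp}. For a function of order $n$ and a small fixed $h$, the norm over $\{0<|r|<s\}$ is $O(s^n)$. So, if $Y$ is large, $H$ is admissible with $\Omega=\Xi$ and $\kappa=|z|^2$ at every point of $\Sigma$ lying over a point $z\in\Pi$. We fix such a $Y\ge e^2(M+2)$, large enough that the holomorphic function
\[
\phi=\alpha_H-\Xi,
\]
defined on the preimage of $\Pi$ in $\Sigma$, satisfies $|\phi|\le1/(2m)$.

\begin{lemma}\label{flat}
For every $n$ one has $\phi=O(|r|^n)$.
\end{lemma}

\begin{proof}
Suppose that $\tilde H=\Xi+\tilde F$, with $\tilde F$ real and of order $n\ge N$, has been obtained from $H$ by finitely many Lie transforms, and that $\alpha_{\tilde H}=\alpha_H$ over the points of $\Pi$ close to $0$. By \eqref{ex1}, $\phi=O(|r|^n)$. It remains to raise the order.

Let $r^n\sum c_{k,l}e^{i(k\theta+lt)}$ be the leading part of $\tilde F$, and put
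\[
\chi=r^n\sum_{(k,l)\neq(0,0)}\frac{c_{k,l}}{i(k\omega+l)}e^{i(k\theta+lt)} .
\]
This function has order $n$. In the (CC) case it is a homogeneous polynomial in $(x,y)$, and in the (AA) case we use $|k\omega+l|^{-1}\le e^{o(|k|)}$. The Hamiltonians $\tilde H^s-\Xi$ have order $n$, uniformly in $s\in[0,1]$. So Lemma \ref{inv} applies over the points of $\Pi$ close enough to $0$. By \eqref{lie2}, $\tilde H^1-\Xi-c_{0,0}r^n$ has order greater than $n$. The time-$2\pi$ map of $\tilde H^1$ is conjugate to $f$, so the uniqueness of the BNF gives $c_{0,0}=0$.
\end{proof}

\section{KAM Normal Forms with prescribed precision}\label{s5}

In this section $j$ is large and $\rho=e^{-j}$. Constants do not depend on $j$, nor on the parameter $E$ below.

\subsection{The resonances at scale $\rho$}
Let $V_0=\{e^{-3}\rho<|z|<e^3\rho\}$. Let $h_j$ be a small positive constant in the (AA) case, and let $h_j=j/(4m)$ in the (CC) case. Then
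\begin{equation}\label{start}
\|F\|_{h_j,V_0}\le\rho^{200}.
\end{equation}
This is clear in the (AA) case. In the (CC) case, over $V_0$ and for $|\Im\theta|\le h_j+1$, we have $|(x,y)|\le C\rho^{1/(4m)}$. So $|F|+|\pa_t^2F|\le C\rho^{N/(2m)}\le C\rho^{500}$ there, and \eqref{start} follows. The growth of $h_j$ is the reason why no arithmetic condition is needed at a fixed point.

Let $\cR_j(K)$ be the set of numbers $x=p/q-\omega$ with $p,q\in\Z$, $1\le q\le K$ and $e^{-4}\rho\le|x|\le e^4\rho$. Let $q_j^*$ be the least $K$ for which this set is not empty, and put
\[
\beta_j=\frac1{h_jq_j^*}.
\]

\begin{lemma}\label{arith}
One has $\sum_j j\beta_j<\infty$.
\end{lemma}

\begin{lemma}\label{radii}
There is $R_j\in[\rho,e^{1/2}\rho]$ such that for every $K>0$
\[
\min_{x\in\cR_j(K)}\bigl||x|-R_j\bigr|\ge\frac{\rho}{C(1+\rho K^2)^2},\qquad
\sum_{x\in\cR_j(K)}\ln\frac{e^7\rho}{\bigl||x|-R_j\bigr|}\le C(1+\rho K^2).
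\]
\end{lemma}

Both lemmas are proved in Appendix \ref{aArith}. From now on $R_j$ and $\beta_j$ are these numbers.

\subsection{The approximation}

\begin{prop}\label{KAM}
For large $j$ and every $E\in[j,e^j]$ there are disks $D_i$ as in Proposition \ref{QA}, satisfying \eqref{QA2}, and a holomorphic function $\tilde\psi$ on the preimage in $\Sigma$ of a neighborhood of $A_j\smallsetminus\bigcup D_i$, such that $|\tilde\psi|\le\rho$ and $|\phi-\tilde\psi|\le Ce^{-3E}$ over $A_j\cap\Pi$.
\end{prop}

\begin{proof}
\emph{1) Parameters.} Put
\[
E_n=200j\,(3/2)^n,\qquad\e_n=e^{-E_n},\qquad\gamma_n=\e_n^{1/10},
\]
so that $\e_0=\rho^{200}$ and $\gamma_0=\rho^{20}$. Let $\bar n$ be the least $n\ge0$ with $E_n\ge3E$. Let $g(x)=\min(x,1/x)^{1/4}$, and for $n<\bar n$ put
\[
\delta_n=c_0h_j\bigl(g(E_n/E)+g(E_n\beta_j)\bigr),\qquad K_n=E_n/\delta_n .
\]
The sums of $g$ along geometric progressions of ratio $3/2$ are uniformly bounded. So we can choose the absolute constant $c_0>0$ such that $\sum\delta_n\le h_j/4$. We put $\sigma_n=h_j-2\sum_{i<n}\delta_i\ge h_j/2$. The loss of width is thus concentrated near the last step and near the step where the first resonance appears. This avoids any logarithmic loss in \eqref{QA2}.

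Since $E_n<3E$ and $h_j$ is bounded below, $\delta_n^{-1}\le C(E/E_n)^{1/4}$. Therefore
\begin{equation}\label{par1}
\delta_n^{-1}\le C\rho^{-1/4},\qquad K_n\le C/\rho,\qquad\sum_{n<\bar n}\frac{K_n^2}{E_n}\le C\sum_{n<\bar n}(E_nE)^{1/2}\le CE .
\end{equation}
Suppose that $K_n\ge q_j^*$ and $x=E_n\beta_j\le1$. Then $q_j^*\le E_n/(c_0h_jx^{1/4})$, that is, $x^{3/4}\ge c_0$. So $E_n\beta_j$ is bounded below whenever $K_n\ge q_j^*$, and
\begin{equation}\label{par2}
\sum_{n<\bar n,\ K_n\ge q_j^*}\frac1{E_n}\le C\beta_j .
\end{equation}

\smallskip\noindent\emph{2) The iteration.}
Starting from $H_0=\Xi+F$, we construct for $n\le\bar n$ open sets $V_n$ of the $z$-plane and Hamiltonians $H_n=\Omega_n+F_n$ such that
\[
\|F_n\|_{\sigma_n,V_n}\le\e_n,\qquad\Omega_n=\Xi+\sum_{i<n}\av{F_i},\qquad V_{i+1}\subset V_i-2\gamma_i\quad(i<n).
\]
Suppose this is done up to $n$. By Cauchy's estimates, over $V_n$,
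\begin{equation}\label{omegan}
|\Omega_n-\Xi|\le2\e_0,\qquad|\Omega_n'-\Xi'|\le\gamma_0,\qquad|\Omega_n''|\le M .
\end{equation}
Consider a sheet of $\Sigma$ over a disk of the $z$-plane. On the part of this sheet lying over $V_n$, the function $\av{F_i}'$, $i<n$, is $C\e_i\gamma_i^{-2}$-Lipschitz in $z$. For two points at distance at most $\gamma_i/2$ this follows from Cauchy's estimate along the segment. For other pairs it follows from $|\av{F_i}'|\le C\e_i/\gamma_i$. So $\Omega_n'-\omega-z$ is $\frac12$-Lipschitz there.

Let $n<\bar n$. Suppose that $|\Omega_n'-p/q|\le\gamma_n$, with $q\le K_n$, at a point over $z\in V_n$. Then $x=p/q-\omega$ satisfies $|z-x|\le2\gamma_0$, and so $x\in\cR_j(K_n)$. By the Lipschitz bound, on each of the $2m$ sheets over $\bD(x,3\gamma_0)$ such points form a set of $z$-diameter at most $4\gamma_n$. For each $x\in\cR_j(K_n)$ we can thus cover their projections by at most $2m$ closed disks of radius $4\gamma_n$, with centers within $2\gamma_0$ of $x$. Let $V_n'$ be $V_n$ minus all these disks, and let $V_{n+1}=V_n'-2\gamma_n$.

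Over $V'_n$ we have $|k\Omega_n'+l|\ge\gamma_n$ for $|k|\le K_n$ and $(k,l)\ne(0,0)$. Let $G$ be the sum of the corresponding modes of $F_n$. Solving $(\pa_t+\Omega_n'\pa_\theta)\chi=G$ mode by mode gives $\|\chi\|_{\sigma_n,V_n'}\le\e_n/\gamma_n$. Apply Lemma \ref{Lie} with $\delta=\delta_n$, $d=\gamma_n$ and $\vartheta=\e_n\gamma_n^{-2}\delta_n^{-1}\le\e_n^{7/10}$, and let $H_{n+1}=H_n^1$. Then
\[
\|F_{n+1}\|_{\sigma_{n+1},V_{n+1}}\le e^{-2\delta_nK_n}\e_n+C\e_n^{17/10}\le\e_n^{3/2}=\e_{n+1},
\]
which completes the induction.

\smallskip\noindent\emph{3) The holes.}
Let the $D_i$ be the removed disks, those of step $n$ being enlarged to radius $8\gamma_n$. Since $4\gamma_n+2\sum_{i\ge n}\gamma_i\le8\gamma_n$, the set $V_{\bar n}$ contains $\{e^{-2}\rho\le|z|\le e^2\rho\}\smallsetminus\bigcup D_i$. The $D_i$ lie in $\{|\Im z|\le10\rho^{20},\ |z|\ge e^{-5}\rho\}$, so they do not meet $\Pi$.

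Let $|z|=R_j$, and let $a$ be the center of a disk attached to $x\in\cR_j(K_n)$. Lemma \ref{radii} and \eqref{par1} give $||x|-R_j|\ge\rho^3/C$, hence $|z-a|\ge\frac12||x|-R_j|$. Also $\ln(e^6\rho/8\gamma_n)\ge E_n/10-j\ge E_n/20$. Lemma \ref{radii}, \eqref{par1} and \eqref{par2} now give
\[
P(z)\le C\sum_{n<\bar n,\ K_n\ge q_j^*}\frac{1+\rho K_n^2}{E_n}\le C(\beta_j+\rho E).
\]

\smallskip\noindent\emph{4) Comparison with $\phi$.}
Put $\tilde\psi=\Omega_{\bar n}-\Xi$. By \eqref{omegan}, $|\tilde\psi|\le\rho$. Let $r$ lie over $z\in A_j\cap\Pi$, so that $|\Im z|\ge(M+2)\rho^2$. The disk $\bD(r,\rho^2)$ projects into $\bD(z,M\rho^2)$, which avoids the holes and lies in $V_{\bar n}$. By \eqref{omegan} and Lemma \ref{Lie}, all the Hamiltonians $H_n^s$ are admissible at $r$, with $\Omega=\Omega_n$ and $\kappa=\rho^2$. Lemma \ref{inv} and \eqref{ex1} give
\[
\alpha_H(r)=\alpha_{H_{\bar n}}(r)=\Omega_{\bar n}(r)+O(\e_{\bar n}),
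\]
and $\e_{\bar n}\le e^{-3E}$.
\end{proof}

\begin{thm}\label{alpha}
One has $\alpha_H=\Xi$ at every point of $\Sigma$ lying over $\Pi$.
\end{thm}

\begin{proof}
For $1\le p\le2m$, let $\ph_p(z)$ and $\psi_p(z)$ be the sums of $\phi^p$ and of $\tilde\psi^p$ over the $2m$ points above $z$. These are single valued holomorphic functions bounded by $1$. On $A_j\cap\Pi$ we have $|\ph_p-\psi_p|\le Ce^{-3E}\le e^{-2E}$. By Lemmas \ref{flat} and \ref{arith} and Proposition \ref{KAM}, Proposition \ref{QA} applies to $\ph_p$. So these $2m$ power sums vanish identically, and Newton's identities give $\phi\equiv0$.
\end{proof}

\section{An analytic $\alpha$-function implies integrability}\label{s6}

This section is local, and constants depend only on $M$.

\begin{prop}\label{rigid}
Let $M\ge1$ and let $\mu>0$ be small enough in terms of $M$. Let $r_*\in\R$ and $\Delta=\bD(r_*,\mu)$. Let $H=\Xi(r)+F$, with $\Xi$ and $F$ real, satisfy
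\[
|\Xi''(r_*)|\ge\mu,\quad\sup_\Delta|\Xi''|\le M,\quad\sup_\Delta\Bigl|\frac{\Xi''}{\Xi''(r_*)}-1\Bigr|\le\frac1{10},\quad\|F\|_{\mu,\Delta}\le\mu^{800}.
\]
Assume that $\alpha_H=\Xi$ near $r_*+i\mu/4$, and let $f$ be the time-$2\pi$ map of $H$. Then there is a real analytic symplectic embedding $Z$ of $\T\times(r_*-\mu/4,r_*+\mu/4)$ such that $\|Z-id\|_{C^1}\le\mu^{700}$ and $f\circ Z=Z\circ\Phi_{2\pi\Xi}$.
\end{prop}

The assumptions on $\Xi$ imply that for $r,r'\in\Delta$
\begin{equation}\label{twist}
|\Xi'(r)-\Xi'(r')|\ge\tfrac\mu2|r-r'|,\qquad|\Im\Xi'(r)|\ge\tfrac\mu2|\Im r| .
\end{equation}
Put
\[
\nu_n=\mu^{2(11/10)^n},\qquad\e_n=\nu_n^{400},\qquad\Delta_0=\Delta,\qquad\Delta_{n+1}=\Delta_n-8\nu_n .
\]
All these disks contain $\Delta_\infty=\bD(r_*,\mu/2)$. We construct by successive Lie transforms real Hamiltonians $H_n=\Xi+F_n$, with $H_0=H$, such that
\begin{equation}\label{ind}
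\|F_n\|_{4\nu_n,\Delta_n}\le\e_n,\qquad\alpha_{H_n}=\Xi\ \text{ near }r_*+i\mu/4 .
\end{equation}
Assume \eqref{ind} for some $n$. In the next two subsections we write $F,\nu,\e$ for $F_n,\nu_n,\e_n$, and we put $\eta=\nu^{100}=\e^{1/4}$ and $K=1/\nu_{n+1}=\nu^{-11/10}$.

\subsection{The resonant terms are negligible}

\begin{lemma}\label{small}
On $\Delta_n-3\nu$ one has $|\av F|\le C\e\nu^{99}$. If $0<|k_0|\le K$ and $k_0\Xi'+l_0$ vanishes at a point $c\in\Delta_n-3\nu$, then $c$ is real and $|F_{k_0,l_0}(c)|\le C\e\nu^{48}$.
\end{lemma}

\begin{proof}
By \eqref{twist}, $H_n$ is admissible with $\kappa=\nu\eta$ on the convex set $W=\{r\in\Delta_n-\nu:\Im r>\eta/2\}$. By analytic continuation, $\alpha_{H_n}=\Xi$ on $W$. So \eqref{ex1} gives $|\av F|\le C\e\nu^{198}$ on $W$. If $r\in\Delta_n-3\nu$ and $\Im r\ge0$, then $r+i\eta\in W$ and $|\av F(r)-\av F(r+i\eta)|\le\e\eta/\nu$. As $\av F$ is real, the first claim follows.

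The point $c$ is real by \eqref{twist}. Let
\[
Q(r)=\sum_{k\neq0,\ l/k=l_0/k_0}F_{k,l}(r)F_{-k,-l}(r).
\]
Then $|Q|\le\e^2$ on $\Delta_n$. Since $F$ and $c$ are real, $Q(c)$ is a sum of squared moduli, and $Q(c)\ge|F_{k_0,l_0}(c)|^2$.

We use \eqref{ex2} at the four points $r_p=c+ip\eta$, $1\le p\le4$. The term $\av{v_1\pa_rF}$ is $O(\e^2\nu^{-2}\eta^{-1})$, and the remainder is $O(\e^3\kappa^{-4})=O(\e^2\nu^{-4})$. We split the sum in \eqref{ex2} into three parts.
\begin{itemize}
\item The terms with $l/k\ne l_0/k_0$ and $|k|>K$ contribute at most $C\kappa^{-2}\e^2e^{-8\nu K}\le\e^2$, because $\nu K=\nu^{-1/10}$.
\item If $l/k\ne l_0/k_0$ and $|k|\le K$, then $|\Xi'(r_p)+l/k|\ge K^{-2}-4M\eta\ge\nu^3$. These terms contribute $O(\e^2\nu^{-6})$.
\item The remaining terms contribute
\[
\frac{\Xi''(r_p)\,Q(r_p)}{2(\Xi'(r_p)-\Xi'(c))^2}=-\frac{Q(c)}{2\Xi''(c)\,p^2\eta^2}+O(\e^2\nu^{-2}\eta^{-1}).
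\]
Here we used $|\Xi''(c)|\ge\nu$, and the Cauchy estimates $Q(r)=Q(c)+O(\e^2\eta/\nu)$ and $\Xi''(r)=\Xi''(c)(1+O(\eta/\nu))$ for $|r-c|\le4\eta$.
\end{itemize}
Since $\alpha_{H_n}(r_p)=\Xi(r_p)$, we obtain
\[
\frac{Q(c)}{2\Xi''(c)\,\eta^2}\cdot\frac1{p^2}=\av F(r_p)+O(\e^2\nu^{-2}\eta^{-1}),\qquad p=1,2,3,4 .
\]
Add these equations with coefficients $1,-3,3,-1$. On the left, $1-\frac34+\frac39-\frac1{16}=\frac{25}{48}$. On the right, the third difference of $\av F$ is $O(\e\eta^3\nu^{-3})=O(\e^2\nu^{-3}\eta^{-1})$ by Cauchy's estimate. Hence $Q(c)\le C\e^2\eta\nu^{-3}=C\e^2\nu^{97}$.
\end{proof}

\subsection{The conjugation step}
Let $|k|\le K$ and $(k,l)\ne(0,0)$. If $k\Xi'+l$ has a zero $c$ in $\Delta_n-3\nu$, which is then unique, put $T_{k,l}=F_{k,l}(c)$. Otherwise put $T_{k,l}=0$. Summing over these $(k,l)$, define the real functions
\[
T=\sum T_{k,l}e^{i(k\theta+lt)},\qquad\chi=\sum\frac{F_{k,l}(r)-T_{k,l}}{i(k\Xi'(r)+l)}\,e^{i(k\theta+lt)} .
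\]
The sum $T$ has at most $CK^2\le C\nu^{-3}$ nonzero terms, and $\nu_{n+1}K=1$. So Lemma \ref{small} gives $\|T\|_{4\nu_{n+1}}\le C\e\nu^{45}$.

On $\Delta_n-4\nu$ we have $|\chi_{k,l}|\le\nu^{-2}\sup_{\Delta_n}|F_{k,l}|$. This is clear if $k=0$. If there is a zero $c$, it follows from Cauchy's estimate and from $|k\Xi'(r)+l|\ge\nu|r-c|$. If $k\neq0$ and there is no zero, then \eqref{twist} and Rouch\'e's theorem on $\bD(r,\nu)$ give $|k\Xi'(r)+l|\ge\mu\nu/2\ge\nu^2$. Thus
\begin{equation}\label{chi}
\|\chi\|_{4\nu,\Delta_n-4\nu}\le\e\nu^{-2}.
\end{equation}

The function $G=(\pa_t+\Xi'\pa_\theta)\chi$ has norm at most $2\e$. The difference $F-G$ is the sum of $\av F$, of $T$, and of the modes of $F$ with $|k|>K$. Apply Lemma \ref{Lie} with $\delta=d=\nu$ and $\vartheta=\e\nu^{-4}$, and let $H_{n+1}=H_n^1$. Then
\[
\|F_{n+1}\|_{4\nu_{n+1},\Delta_{n+1}}\le C\bigl(\e\nu^{99}+\e\nu^{45}+\e e^{-2\nu K}+\e^2\nu^{-4}\bigr)\le\e\nu^{40}=\e_{n+1}.
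\]
Lemma \ref{inv} gives $\alpha_{H_{n+1}}=\alpha_{H_n}$ near $r_*+i\mu/4$. This proves \eqref{ind} for $n+1$.

\subsection{Convergence}
Let $\Psi_n$ be the change of variables of step $n$, and let $Z_n=\Psi_0\circ\dots\circ\Psi_{n-1}=id+w_n$. With the $\chi$ and $L$ of step $n$,
\[
w_{n+1}=e^Lw_n+\int_0^1e^{sL}X_\chi\,ds .
\]
By \eqref{chi}, \eqref{cauchy} and Lemma \ref{Lie},
\[
\|w_{n+1}-w_n\|_{\nu_n,\Delta_n-7\nu_n}\le C\e_n\nu_n^{-4}\bigl(1+\|w_n\|_{4\nu_n,\Delta_n}\bigr).
\]
So $w_n$ and its first derivatives in $(\theta,r)$ converge in the norm $\|\cdot\|_{0,\Delta_\infty}$. The limit $w=(u,v)$ and its first derivatives in $(\theta,r)$ have norm at most $\mu^{750}$.

We pass to the limit in the identity $\pa_tZ_n+DZ_n\,X_{H_n}=X_H\circ Z_n$. From now on $F$ is again the original perturbation. For real $\theta,t$ and $r\in\Delta_\infty$ we obtain
\begin{equation}\label{limit}
\begin{aligned}
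(\pa_t+\Xi'(r)\pa_\theta)u&=\Xi'(r+v)-\Xi'(r)+\pa_rF(\theta+u,r+v,t),\\
(\pa_t+\Xi'(r)\pa_\theta)v&=-\pa_\theta F(\theta+u,r+v,t).
\end{aligned}
\end{equation}
Let $Z=id+w(\cdot,\cdot,0)$. On the real domain it is a $C^1$ limit of symplectic maps and is $C^1$-close to the identity, so it is a symplectic embedding. By \eqref{limit}, $id+w$ sends orbits of $\Xi$ to orbits of $H$. Hence $f\circ Z=Z\circ\Phi_{2\pi\Xi}$.

\subsection{Analyticity in the angle}
The widths $4\nu_n$ tend to $0$, so it remains to prove that $Z$ is analytic in $\theta$. Fix $r$ in $\Delta'=\bD(r_*+i\mu/4,\mu/8)$. By \eqref{twist}, the operator $\pa_t+\Xi'(r)\pa_\theta$ has an inverse of norm at most $16\mu^{-2}$ on the elements of mean zero of any $\cA_h$.

Subtract the means in \eqref{limit}, apply this inverse, and add the constants $\av u(r)$ and $\av v(r)$, regarded as given. This writes \eqref{limit} as a fixed point equation for the pair $(u,v)$. Consider it on the ball
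\[
\{(\tilde u,\tilde v)\in\cA_h^2:\ \|\tilde u\|_h+\mu^{-3}\|\tilde v\|_h\le\mu^2\},\qquad h=0\ \text{ or }\ h=\mu/2 .
\]
On this ball $\|e^{ik(\theta+\tilde u)}\|_h\le e^{3\mu|k|/4}$. So the terms containing $F$ are well defined, and their sizes and Lipschitz constants in the above norm are $O(\mu^{700})$. The given constants also have size $O(\mu^{700})$. The term $\Xi'(r+\tilde v)-\Xi'(r)$ vanishes at $\tilde v=0$, and it contributes at most $16\mu^{-2}\cdot2M\mu^3=32M\mu$ to the Lipschitz constant.

We thus have a contraction of the ball for both values of $h$, and the two fixed points coincide. The fixed point for $h=0$ is $w(\cdot,r,\cdot)$. Therefore $\|w(\cdot,r,\cdot)\|_{\mu/2}\le1$ for $r\in\Delta'$.

The $k$-th Fourier coefficient of $\theta\mapsto w(\theta,r,0)$ is holomorphic in $r\in\Delta_\infty$. It is bounded by $1$ on $\Delta_\infty$ and by $e^{-\mu|k|/2}$ on $\Delta'$. By the two constants theorem \cite{Ra}, it is bounded by $e^{-b|k|}$ on $\bD(r_*,\mu/4)$, with $b>0$ independent of $k$. So $Z$ is real analytic, and Proposition \ref{rigid} is proved.\qed

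\section{Proof of the Main Theorems and of Theorem \ref{A}}\label{s7}

We work in the coordinates of Lemma \ref{susp}.

\subsection{Proof of Main Theorem \ref{M2}}
Assume that $BNF(f)$ converges. The twist condition means that $m=1$. Take $r_*=0$ and $\mu$ small. Then $\|F\|_{\mu,\Delta}\le C\mu^N\le\mu^{800}$, and the assumptions on $\Xi$ in Proposition \ref{rigid} hold. At $r=i\mu/4$ we have $z=i\Xi''(0)\mu/4+O(\mu^2)\in\Pi$, so $\alpha_H=\Xi$ near this point by Theorem \ref{alpha}. Proposition \ref{rigid} gives a real analytic conjugacy $Z$ near $O$.

The circle $Z^{-1}(O)$ is invariant under $\Phi_{2\pi\Xi}$ and has rotation number $\omega$, so it is $O$. The restriction $Z|_O$ commutes with an irrational rotation, so it is a rotation. We remove it by composing $Z$ with a rotation. The converse implication follows from the uniqueness of the BNF.\qed

\subsection{Proof of Main Theorem \ref{M1}}
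Let $r_*\ne0$ be real and small. In the (CC) case we take $r_*>0$ and the positive branch of $\sqrt r$. Put $\mu=|r_*|^{m+1/2}$. We have
\[
|\Xi''(r_*)|\asymp|r_*|^{m-1},\qquad\mu=o(|r_*|),\qquad\|F\|_{\mu,\Delta}\le C|r_*|^N\le\mu^{800}.
\]
At $r_*+i\mu/4$ we have $|\Im z|\asymp|r_*|^{2m-1/2}$ and $|z|^2\asymp|r_*|^{2m}$, so $z\in\Pi$. By Theorem \ref{alpha}, Proposition \ref{rigid} applies and gives a conjugacy $Z_{r_*}=id+(u,v)$. The shears $(\theta,r)\mapsto(\theta+a(r),r)$ are symplectic and commute with $\Phi_{2\pi\Xi}$. Composing on the right with one of them, we arrange that $\int_\T u\,d\theta=0$ for every $r$. The $C^1$ bound is only multiplied by a constant.

We claim that the maps $Z_{r_*}$, restricted to the annuli $|r-r_*|<\mu/8$, agree on overlaps. If two such annuli, centered at $r_*$ and $r_*'$, meet, their values of $\mu$ are comparable. So $g=Z_{r_*}^{-1}\circ Z_{r_*'}$ is defined on the overlap, is close to the identity, and commutes with $\Phi_{2\pi\Xi}$. It therefore preserves the rotation number $\Xi'(r)$, and hence $r$. When $\Xi'(r)$ is irrational, $g$ acts on $\T\times\{r\}$ as a rotation, which is the identity by our normalization. The claim follows by continuity.

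We obtain a real analytic symplectic map $Z$ on a neighborhood of $O$ with $O$ removed, such that $f\circ Z=Z\circ\Phi_{2\pi\Xi}$. In the coordinates $(\theta,r)$, the map $Z-id$ and its first derivatives are $O(|r|^{700})$. In the (CC) case, passing to $(x,y)$ costs at most a factor $C/|r|$. So $Z$ extends to a $C^1$ map, with $Z=id$ and $DZ=id$ on $O$. It is thus a diffeomorphism near $O$.\qed

\subsection{Proof of Theorem \ref{A}}
The conjugacy just constructed, composed with the change of coordinates of Lemma \ref{susp}, satisfies $r\circ Z=(1+o(1))r$. So for small $\rho$, every point of $\{0<|r|<\rho\}$ lies on a real analytic invariant circle $Z(\{r=c\})$ contained in $\{|r|<2\rho\}$. This circle consists of periodic points when $\Xi'(c)$ is rational. Such values $c>0$ accumulate at $0$, because $\Xi'$ is not constant.\qed

\section{Divergent normal forms: proof of Theorems \ref{B} and \ref{C}}\label{s8}

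The orbits of the planar maps considered here correspond to the solutions of a recurrence
\begin{equation}\label{rec}
x_{i+1}+x_{i-1}=2c\,x_i+g(x_i).
\end{equation}
Near an elliptic fixed point placed at $x=0$, we have $c=\cos2\pi\omega$ and $g=O(x^2)$. For the H\'enon map $g=x^2$. For $R_\omega\circ S_1$ with $d=1$, $g=\sin(2\pi\omega)x^3$. For the standard map at $(\pi,0)$, $g=\lambda(x-\sin x)$. By Theorem \ref{A}, it suffices to check that periodic points are countable and that the BNF is not trivial.

\subsection{Periodic points}

\begin{lemma}\label{count}
If $g$ is a polynomial of degree at least $2$, then \eqref{rec} has countably many periodic solutions. The standard map with $\lambda\ne0$ has countably many periodic points in $\T\times\R$.
\end{lemma}

\begin{proof}
The first statement is well known \cite{FM}. The complex solutions of period $q$ form an algebraic subset of $\C^q$. Looking at the largest $|x_i|$ shows that this set is bounded, so it is finite.

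For the standard map, fix $p,q$ and consider the analytic set $\mathcal V\subset\C^q$ of solutions of $x_{i+1}-2x_i+x_{i-1}=\lambda\sin x_i$ with $x_{i+q}=x_i+2\pi p$. On $\mathcal V$ we have $\sinh|\Im x_i|\le|\sin x_i|\le C(1+|x|)$. So $\Re\sum x_i^2\to+\infty$ as $|x|\to\infty$ in $\mathcal V$. The function $\exp(-\sum x_i^2)$ therefore attains its maximum modulus on each irreducible component of $\mathcal V$, and is a nonzero constant there. Each component is then compact, hence a point.
\end{proof}

\subsection{The normal forms are not trivial}

\begin{lemma}\label{nontriv}
Let $\omega$ be irrational and $c=\cos2\pi\omega$. If $g=x^2$, or if $g=bx^3+O(x^4)$ with $b\ne0$, then the BNF of \eqref{rec} at $0$ is not trivial.
\end{lemma}

\begin{proof}
Suppose it is trivial. The formal linearization gives a series $x(\theta)=\sum_ka_ke^{ik\theta}$, whose coefficients are formal series in an amplitude $a$, such that
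\[
x(\theta+2\pi\omega)+x(\theta-2\pi\omega)=2c\,x(\theta)+g(x(\theta)).
\]
Here $a_k=O(a^{|k|})$ and $a_0=O(a^2)$. After a formal translation of $\theta$ and a reparametrization of $a$, we may assume $a_1=a_{-1}=a$. The equation reads $D_ka_k=g(x)_k$, where $D_k=2\cos(2\pi k\omega)-2c$ vanishes only for $k=\pm1$. The equations with $k\neq\pm1$ determine the coefficients $a_k=a_{-k}$, and we must have $g(x)_1=0$.

In the cubic case $g(x)_1=3ba^3+O(a^4)$, a contradiction. If $g=x^2$, then
\[
g(x)_1=2(aa_0+aa_2+a_2a_3)+O(a^7),
\]
while, up to $O(a^5)$,
\[
D_0a_0=2a^2+a_0^2+2a_2^2,\qquad D_2a_2=a^2+2a_0a_2+2aa_3,\qquad D_3a_3=2aa_2 .
\]
The coefficient of $a^3$ in $g(x)_1$ vanishes only if $D_0+2D_2=2(c-1)(4c+1)=0$, that is, $c=-1/4$. In that case $D_0=\frac52$, $D_2=-\frac54$ and $D_3=\frac{15}8$. Up to $O(a^5)$ we get
\[
a_0=\tfrac45a^2+\tfrac{96}{125}a^4,\qquad a_2=-\tfrac45a^2+\tfrac{896}{375}a^4,\qquad a_3=-\tfrac{64}{75}a^3 .
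\]
So the coefficient of $a^5$ in $g(x)_1$ is $\frac{192}{25}\ne0$, again a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Items (1) and (2) follow from Theorem \ref{A} and Lemmas \ref{count} and \ref{nontriv}, after a linear symplectic change of coordinates.

For item (3), parametrize the graph by $(X(\theta),\Gamma(\theta))$ so that the dynamics is $\theta\mapsto\theta+2\pi\omega$, where $X$ is a real analytic circle diffeomorphism. In the symplectic coordinates $(\theta,r)\mapsto(X(\theta),\Gamma(\theta)+r/X'(\theta))$ the map is of the form (AA). Its angular component is
\[
\theta+2\pi\omega+\frac r{X'(\theta)X'(\theta+2\pi\omega)}+O(r^2).
\]
The second derivative of the BNF at $0$ is the mean of the coefficient of $r$, which is positive. We conclude by Theorem \ref{A} and Lemma \ref{count}.\qed

\subsection{Proof of Theorem \ref{C}}
For $d=1$, the BNF of $R_\omega\circ S_1$ diverges by Theorem \ref{A} and Lemmas \ref{count} and \ref{nontriv}. For $d>1$ the map is the product of this planar map with rotations, so its BNF diverges as well.

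For the second statement we combine a rescaling with P\'erez-Marco's use of potential theory \cite{PM}. For $n\in\N^d$, the coefficient $b_n$ of $r^n$ in the BNF is a polynomial in the nonlinear Taylor coefficients of the map. It is multiplied by $s^{2|n|-2}$ when $f$ is replaced by $f_s=s^{-1}f(s\,\cdot)$. Put $f_0=R_\omega$. Then $p_n(s,\zeta)=b_n(f_s\circ S_\zeta)$ is a polynomial, and
\[
p_n(s,s^2\zeta)=s^{2|n|-2}p_n(1,\zeta).
\]
Take $s=\zeta^{-1/2}$ and let $\zeta\to+\infty$. This shows that $p_n(1,\cdot)$ has degree at most $|n|-1$, and that its coefficient of $\zeta^{|n|-1}$ is $b_n(R_\omega\circ S_1)$.

Suppose that the set of $\zeta$ for which $BNF(f\circ S_\zeta)$ converges has positive capacity. Then so does, for some integer $A$, the compact set
\[
\Lambda=\{\zeta\in[-A,A]:\ |p_n(1,\zeta)|\le A^{|n|}\text{ for all }n\}.
\]
A monic polynomial of degree $k$ has maximum modulus at least $\operatorname{cap}(\Lambda)^k$ on $\Lambda$ \cite[\S5.5]{Ra}. Hence $|b_n(R_\omega\circ S_1)|\le A^{|n|}\operatorname{cap}(\Lambda)^{1-|n|}$ for all $n$. This contradicts the first statement.\qed

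\appendix

\section{Two analytic lemmas}

\subsection{Proof of Lemma \ref{Lie}}\label{aLie}
By \eqref{cauchy}, the norms $\|\cdot\|_{h-\delta,V-d}$ of $\pa_r\chi$ and $\pa_\theta\chi$ are at most $C\vartheta\delta$ and $\vartheta d$ respectively. Divide the remaining margins $\delta$ and $d$ into $n$ equal parts. Each application of $L$ uses one part and multiplies the norm by at most $Cn\vartheta$. So
\[
\|L^nP\|_{h-2\delta,V-2d}\le(Cn\vartheta)^n\|P\|_{h,V}.
\]
Since $n^n\le e^nn!$, summing over $n\ge1$ gives the first estimate. The second follows from \eqref{lie2}.\qed

\subsection{Proof of Lemma \ref{PL}}\label{aPL}
Choose a component of $\Pi$ on which $\ph\not\equiv0$. One of the maps $w=\mp1/z$ sends it onto the half-plane $\{y>0\}$, where $y=\Im w-Y$. There $u=-\ln|\ph|$ is superharmonic, nonnegative and not identically $+\infty$. Let $a=\inf u/y\in[0,\infty)$ and $u_1=u-ay$. Then $u_1\ge0$ and $\inf u_1/y=0$.

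If the lemma fails, there are $b>0$ and arbitrarily large $R$ such that $u\ge2bR$ on $\{|w|=R,\ y>0\}$. Choose $0<\vartheta<\pi/4$ with $2a\vartheta\le b$, and let $J=\{e^{is}:\vartheta\le s\le2\vartheta\}$. For such large $R$, the arc $RJ$ lies in the half-plane and $u_1\ge bR$ on it.

Let $g$ be the harmonic measure of $J$ in the unit disk. Let $w^*=w-2iy$ be the reflection of $w$ in the line $y=0$, and note that $|w^*|<|w|$ when $y>0$. On $\{|w|<R,\ y>0\}$ the function $g(w/R)-g(w^*/R)$ is harmonic. Its upper limit at the boundary is at most $1$ on $RJ$ and at most $0$ elsewhere. By the minimum principle,
\[
u_1(w)\ge bR\,\bigl(g(w/R)-g(w^*/R)\bigr).
\]
The vertical derivative of $g$ at $0$ is $g_0=\frac1\pi\int_\vartheta^{2\vartheta}\sin s\,ds>0$. Letting $R\to\infty$ gives $u_1\ge2bg_0y$ everywhere, a contradiction.\qed

\section{Two arithmetic lemmas}\label{aArith}

\subsection{Proof of Lemma \ref{arith}}
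The indices with $q_j^*\ge e^{j/3}$ contribute a convergent sum. For any other large $j$, a fraction $p/q$ realizing $q=q_j^*$ satisfies $|p/q-\omega|\le e^{4-j}<1/(2q^2)$. By Legendre's theorem it is a convergent $p_n/q_n$. A given convergent occurs for at most $9$ values of $j$. Since $|p_n/q_n-\omega|\ge1/(2q_nq_{n+1})$, these values satisfy $j\le5+2\ln q_{n+1}$.

In the (CC) case $j/h_j=4m$, so the remaining sum is at most $C\sum1/q_n$. This is finite for every irrational $\omega$. In the (AA) case it is at most $C\sum(1+\ln q_{n+1})/q_n$, which is finite by the Brjuno condition.\qed

\subsection{Proof of Lemma \ref{radii}}
For $i\ge0$ define $L_i$ by $\rho L_i^2=2^i$. Distinct points of $\cR_j(L_i)$ are at least $L_i^{-2}=2^{-i}\rho$ apart, so there are at most $C2^i$ of them. For every $i$ and every $x\in\cR_j(L_i)$, remove from $[\rho,e^{1/2}\rho]$ the points within $b4^{-i}\rho$ of $|x|$. The total length removed is at most $Cb\rho$. So if $b$ is a small absolute constant, some point $R_j$ remains.

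Given $K$, let $i\ge0$ be minimal with $K\le L_i$. Then $2^i\le2(1+\rho K^2)$, which gives the first inequality.

For the second, split $\cR_j(L_i)$ into four groups according to the signs of $x$ and of $|x|-R_j$. In each group, order the distances $||x|-R_j|$ increasingly. The first is at least $b4^{-i}\rho$, the $(n+1)$-th is at least $n2^{-i}\rho$, and all are at most $e^4\rho$. So all terms of the sum are positive, and each group contributes at most
\[
C(1+i)+\sum_{1\le n\le e^72^i}\ln\frac{e^72^i}n\le C2^i .
\]
This proves the lemma.\qed

\end{document}
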